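\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\half}{\frac12}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Mass quantization for the half-wave equation]{Mass quantization for all blow-up solutions to the $L^2$-critical half-wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the mass quantization conjecture for the $L^2$-critical half-wave equation in every dimension, with no assumption on the mass, the energy, the symmetry or the blow-up rate. A solution whose energy norm blows up in finite time has finitely many singularities. Each of them absorbs at least the mass of the ground state, at the scale of a backward light cone, and elsewhere the solution converges strongly in $L^2$. In dimension one the result covers all $H^{1/2}$ data, and the convergence away from the singularities holds in the energy space, and in $C^\infty$ for smooth data. In that dimension the equation has no dispersive decay and carries solitary waves of arbitrarily small mass, so the $L^2$ methods of the Schr\"odinger theory do not apply. We show instead that the energy travels at finite speed through any region whose mass is below that of the ground state, however singular the solution is outside this region.
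\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
We study the focusing $L^2$-critical half-wave equation
\begin{equation}\label{equa}
 i\partial_tu=Du-|u|^{\frac2d}u,\qquad u(0)=u_0,\qquad (t,x)\in[0,T)\times\R^d,
\end{equation}
where $D=(-\Delta)^{1/2}$ is the Fourier multiplier with symbol $|\xi|$. The main case is the cubic equation on the line. It is the first order counterpart of the $L^2$-critical nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
 i\partial_tu+\Delta u+|u|^{\frac4d}u=0 .
\end{equation}

The basic question about large blow-up solutions of such equations is the \emph{mass quantization conjecture}, which goes back to Bourgain \cite{B00} and was formulated for \eqref{NLS} by Merle and Rapha\"el \cite{MR05}. It asserts that the mass concentrates at finitely many points, that each point receives at least the mass of the ground state, and that the rest of the solution has a strong limit in $L^2$. Examples with several singularities were given in \cite{M90,RSZ24}, and the conjecture for \eqref{NLS} has just been settled by L.~Zhang \cite{Z26}.

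Motivated by this conjecture, Cao, Su and Zhang \cite{CSZ22} constructed solutions of the one-dimensional equation \eqref{equa} that concentrate one ground state at each point of a given finite set. Their solutions, like the other known examples, are perturbations of ground states. To our knowledge it was not known whether a general solution of \eqref{equa} has a finite blow-up set, or even a weak limit at the blow-up time.

Two features of \eqref{equa} stand in the way. First, a small mass does not make the flow perturbative. On the line there are travelling waves of arbitrarily small mass at every scale \cite{KLR13}, and the flow map is not uniformly continuous in $L^2$ \cite{CP18}. Second, the conserved energy gives no direct bound on any part of the solution. The local energy at a singularity may tend to $-\infty$, and the nonlocal operator $D$ couples this singularity instantly to every other point.

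In this paper we prove the conjecture for \eqref{equa}. We also show that the solution stays regular away from the singularities.

\subsection{Existing results}
Throughout, $p:=2+\frac2d$ and $f(u):=|u|^{p-2}u$. Equation \eqref{equa} is invariant under translations, phase rotations and the scaling $u\mapsto\la^{d/2}u(\la t,\la x)$. It conserves
\[
 M(u):=\|u\|_{L^2}^2,\qquad E(u):=\half\|D^\half u\|_{L^2}^2-\frac1p\|u\|_{L^p}^p .
\]
For $d=1$ and $u_0\in H^s(\R)$, $s\ge\half$, there is a unique maximal solution in $C([0,T);H^s)$, and $T<\infty$ implies $\|u(t)\|_{H^{1/2}}\to\infty$; see \cite{KLR13}.

The ground state $Q$ is the positive radial solution of $DQ+Q=f(Q)$ that optimizes the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
 \frac2p\|g\|_{L^p}^p\le\Big(\frac{\|g\|_{L^2}}{\|Q\|_{L^2}}\Big)^{\frac2d}\|D^\half g\|_{L^2}^2,\qquad g\in H^\half(\R^d).
\end{equation}
By \cite{FL13,FLS16}, the optimizers are exactly the functions $aQ(b(\cdot-y))$ with $a\in\mathbb C$, $b>0$, $y\in\R^d$. In particular, there is no blow-up in $H^{1/2}$ when $M(u)<\|Q\|_{L^2}^2$.

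At the threshold mass, blow-up solutions were constructed by Krieger, Lenzmann and Rapha\"el \cite{KLR13} for $d=1$, and by Georgiev and Li \cite{GL2,GL3} for $d=2,3$. Slightly above the threshold and for $d=1$, Kim, Kwon and Park \cite{KKP25} constructed solutions with a regular residual. In the same regime Park \cite{P26} proved finite time blow-up at negative energy, and a log-log upper bound on the rate was obtained in \cite{KKP26}.

The closest non-perturbative result for first order dispersion is due to Lenzmann and Lewin \cite{LL11}, and concerns the boson star equation in $\R^3$. They proved that $|u(t)|^2$ converges to a measure with at least one atom of critical mass. They established the analogue of the conjecture for radial solutions, and stated the general case as a conjecture.

\subsection{Main results}
By a \emph{solution} on $[0,T)$ we mean a function satisfying \eqref{equa} that belongs to $C([0,T);H^\half)$ if $d=1$, and to $C([0,T);H^1)$ if $d\geq2$. It \emph{blows up at time $T$} if $T<\infty$ and $\sup_{t<T}\|u(t)\|_{H^{1/2}}=\infty$. For $d=1$ this includes every solution with a finite maximal time. A \emph{localization function} is a real function that differs from a constant by an element of $C_c^\infty(\R^d)$.

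\begin{theorem}[Mass quantization]\label{thm-main}
Let $d\ge1$ and let $u$ be a solution that blows up at time $T$. There exist a nonempty finite set $S=\{x_k\}_{k=1}^K\subset\R^d$, numbers $m_k\ge\|Q\|_{L^2}^2$ and a function $u^*\in L^2(\R^d)$ such that the following holds as $t\to T^-$.

$(i)$ Against bounded continuous test functions,
\[
 |u(t)|^2\rightharpoonup\sum_{k=1}^Km_k\delta_{x=x_k}+|u^*|^2,
\]
and $u(t)\to u^*$ in $L^2\big(\R^d\setminus\bigcup_kB(x_k,r)\big)$ for every $r>0$.

$(ii)$ If $\chi$ is a localization function vanishing near $S$, then $\chi u(t)$ is bounded in $H^\half$ and $\chi u^*\in H^\half$. If $d=1$, then $\chi u(t)\to\chi u^*$ strongly in $H^\half$.

$(iii)$ There is $C>0$, depending only on $d$ and $M(u)$, such that for all $A\ge1$,
\begin{equation}\label{cone}
 \limsup_{t\to T^-}\int_{\dist(x,S)\ge A(T-t)}|u(t)-u^*|^2dx\le\frac CA .
\end{equation}
Moreover, if $\vf$ is a localization function equal to $1$ near some $x_k$, then for $t$ close to $T$,
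\begin{equation}\label{rate}
 \|D^\half(\vf u(t))\|_{L^2}^2\ge\frac1{C(T-t)} .
\end{equation}
\end{theorem}

By $(i)$, $M(u)=\sum_km_k+\|u^*\|_{L^2}^2$. By $(ii)$ and \eqref{rate}, $S$ is exactly the set of points near which the energy norm blows up. Together with \cite[Theorem 1.1]{CSZ22}, which realizes every finite subset of $\R$ with $m_k=\|Q\|_{L^2}^2$ and $u^*=0$, this gives the following.

\begin{corollary}[Blow-up sets]
For $d=1$, a subset of $\R$ is the blow-up set of a solution to \eqref{equa} if and only if it is finite and nonempty. The least mass of a solution that blows up at $K$ points is $K\|Q\|_{L^2}^2$.
\end{corollary}

The next two results describe the solution at the singularities and away from them.

\begin{theorem}[Bubbles]\label{thm-bubble}
In the setting of Theorem \ref{thm-main}, fix $1\le k\le K$. There exist $t_n\to T^-$, $\la_n>0$, $y_n\in\R^d$ and $V\in H^\half$ such that $\la_n+|y_n-x_k|=O(T-t_n)$ and
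\[
 \la_n^{\frac d2}u(t_n,y_n+\la_n\,\cdot)\rightharpoonup V\ \text{ in }L^2,\qquad E(V)\le0,\qquad \|Q\|_{L^2}^2\le\|V\|_{L^2}^2\le m_k .
\]
If $m_k=\|Q\|_{L^2}^2$, one can take $V=e^{i\gamma}Q$, and then for small $r>0$,
\[
 u(t_n)-u^*-\la_n^{-\frac d2}Q\Big(\frac{\cdot-y_n}{\la_n}\Big)e^{i\gamma}\to0\quad\text{in }L^2(B(x_k,r)).
\]
If $K=1$, the times $t_n$ can be extracted from any sequence tending to $T$.
\end{theorem}

\begin{theorem}[Regularity away from the singularities]\label{thm-reg}
In the setting of Theorem \ref{thm-main}, let $d=1$ and $u_0\in H^n(\R)$ for an integer $n\ge1$. Then $u(t)$ is bounded in $H^n_{loc}(\R\setminus S)$. In particular, if $u_0\in\bigcap_nH^n(\R)$, then $u(t)\to u^*$ in $C^\infty_{loc}(\R\setminus S)$.
\end{theorem}

These results come from a local estimate that holds for all solutions. For an open set $\Omega\subset\R^d$ put
\[
 [g]_\Omega^2:=c_d\iint_{\Omega\times\Omega}\frac{|g(x)-g(y)|^2}{|x-y|^{d+1}}dxdy,
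\]
with $c_d$ chosen so that $[g]_{\R^d}=\|D^\half g\|_{L^2}$.

\begin{theorem}[Finite speed of propagation of the energy]\label{thm-local}
Let $0<m<\|Q\|_{L^2}^2$ and $M>0$. There are $c,C>0$, depending only on $d,m,M$, with the following property. If $u$ is a solution on $[0,T)$ of mass $M$ and $\int_{B(x_0,2R)}|u_0|^2dx\le m$, then
\[
 [u(t)]^2_{B(x_0,R/2)}\le C\Big([u_0]^2_{B(x_0,R)}+\frac1R\Big),\qquad 0\le t<\min\{T,cR\}.
\]
\end{theorem}

\begin{remark}
Outside $B(x_0,2R)$, only the mass of $u$ enters Theorem \ref{thm-local}. The threshold $\|Q\|_{L^2}^2$ is optimal, as the minimal mass solutions of \cite{KLR13} show.

Theorem \ref{thm-main}\,$(i)$ is the conjecture in the form given in \cite{MR05}. We do not determine which values $m_k\ge\|Q\|_{L^2}^2$ occur, and in particular we do not prove that $m_k$ is an integer multiple of $\|Q\|_{L^2}^2$. When $m_k>\|Q\|_{L^2}^2$, Theorem \ref{thm-bubble} gives one bubble at $x_k$, not a resolution of the whole singular part.
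\end{remark}

We now compare the proof with those in \cite{Z26} and \cite{LL11}.

\medskip
\paragraph{\bf $(i)$ Distinction between half-wave and Schr\"odinger equations}
The proof in \cite{Z26} is built on a localized virial identity, and for \eqref{NLS} one also has Strichartz and local smoothing estimates in $L^2$. For \eqref{equa}, the second derivative of the localized mass is not given by a virial identity, and for $d=1$ there are no such estimates. We work with the localized energy instead. For \eqref{NLS} its flux loses a derivative. For \eqref{equa} the flux is of the same order as the energy, and the singularities contribute to it only through their mass.

There is still a loss, in the size of the domain. Roughly, the kinetic energy $e(t,r)$ in a ball of radius $r$ obeys
\[
 e(t,r)\le\theta\,e(t,r+h)+\frac Ch\int_0^te(s,r+h)\,ds+Ch^{-\ell},
\]
and $\theta<1$ when the mass in the larger ball is below $\|Q\|_{L^2}^2$. Since the loss in the integral term is exactly $h^{-1}$, this inequality closes on shrinking balls. We use for this the weighted norms from the proof of the abstract Cauchy--Kowalewski theorem by Nirenberg \cite{N72} and Nishida \cite{N77}. The overall scheme, a local regularity criterion followed by a count of the points where it fails, is modelled on Struwe's work on the harmonic map flow \cite{S85}.

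\medskip
\paragraph{\bf $(ii)$ Distinction between power and Hartree nonlinearities}
We take from \cite{LL11} the observation that the localized mass is Lipschitz in time. There, the Hartree nonlinearity is bounded in $H^{-1}$ by the mass, which yields a weak limit $u^*$, and Newton's theorem gives the strong convergence for radial solutions. The mass gives no bound on a power nonlinearity, so here even the existence of $u^*$ has to come from the energy estimate.

For $d=1$ the energy space also fails, by a logarithm, to embed into $L^\infty$. The commutator argument of Constantin, E and Titi \cite{CET94} for the energy identity then loses a logarithm too. We remove this loss by selecting the mollification scale. This gives the strong convergence in Theorem \ref{thm-main}\,$(ii)$.

\medskip
\paragraph{\bf Organization of paper}
Section \ref{Sec-Mass} treats the localized mass. In Section \ref{Sec-Energy} we study the localized energy and prove Theorem \ref{thm-local}. Theorem \ref{thm-main} is proved in Section \ref{Sec-Main}, and Theorems \ref{thm-bubble} and \ref{thm-reg} in Section \ref{Sec-Fine}. The Appendix collects the facts about $D$ and $H^{1/2}$ that we use.

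\medskip
\paragraph{\bf Notations}
We write $\langle v,w\rangle=\int v\overline w\,dx$, also for the duality between $H^{-1/2}$ and $H^{1/2}$. We set $M:=M(u)$, $M_Q:=\|Q\|_{L^2}^2$, $p':=p/(p-1)$ and $[D,\vf]g:=D(\vf g)-\vf Dg$. By the Sobolev embedding, every solution satisfies $f(u)\in C([0,T);L^2)$. Hence $u\in C^1([0,T);H^{-1/2})$, and $u\in C^1([0,T);L^2)$ if $u\in C([0,T);H^1)$. In Sections \ref{Sec-Mass} and \ref{Sec-Energy}, constants depend only on $d$ and $M$ unless stated otherwise.

\section{Localized mass}\label{Sec-Mass}

This section follows \cite{LL11}. For a localization function $\vf$, equation \eqref{equa} gives
\[
 \frac d{dt}\int\vf|u|^2dx=2\im\langle Du,\vf u\rangle=i\langle[D,\vf]u,u\rangle .
\]
The commutator is bounded on $L^2$ by Lemma \ref{lem-comm}. By scaling, for a fixed localization function $\theta$ and all $x_0\in\R^d$, $R>0$,
\begin{equation}\label{mass-flux}
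 \Big|\frac d{dt}\int\theta\Big(\frac{x-x_0}R\Big)|u|^2dx\Big|\le\frac{C_\theta}R .
\end{equation}

\begin{lemma}[Limit measure]\label{lem-mu}
Let $u$ be a solution on $[0,T)$ with $T<\infty$. Then
\begin{equation}\label{tight}
 \lim_{R\to\infty}\ \sup_{t<T}\int_{|x|\ge R}|u(t)|^2dx=0 .
\end{equation}
As $t\to T^-$, $|u(t)|^2$ converges against bounded continuous functions to a measure $\mu$ of total mass $M$. For all $x_0\in\R^d$, $R>0$ and $t<T$,
\begin{equation}\label{atom}
 \int_{B(x_0,R)}|u(t)|^2dx\ge\mu(\{x_0\})-C\,\frac{T-t}R .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\theta\in C_c^\infty(B(0,1))$ with $0\le\theta\le1$ and $\theta=1$ on $B(0,\half)$. Applying \eqref{mass-flux} to $1-\theta$, we get
\[
 \int_{|x|\ge R}|u(t)|^2dx\le\int_{|x|\ge R/2}|u_0|^2dx+\frac{CT}R,
\]
which proves \eqref{tight}. For $\vf\in C_c^\infty$ the function $\int\vf|u|^2dx$ is Lipschitz in time, so it has a limit at $T$. With \eqref{tight} this gives $\mu$. Integrating \eqref{mass-flux} from $t$ to $T$ gives \eqref{atom}.
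\end{proof}

\section{Localized energy}\label{Sec-Energy}

For a localization function $\vf$ and $v\in H^\half$, define
\[
 E_\vf(v):=\half\|D^\half(\vf v)\|_{L^2}^2-\frac1p\int\vf^2|v|^pdx,\qquad B_\vf(v):=D(\vf v)-\vf f(v).
\]

\subsection{The energy identity}
Part $(ii)$ of the next lemma does not assume continuity in the energy space. This will allow us to use it at the blow-up time.

\begin{lemma}[Local energy identity]\label{lem-id}
Let $J$ be a compact interval and let $v$ solve $i\partial_tv=Dv-f(v)+G$ on $J$, with $G\in L^\infty(J;L^2)$. Assume one of the following.

$(i)$ $d\ge1$ and $v\in C(J;H^1)$.

$(ii)$ $d=1$, $v\in C(J;L^2)\cap L^\infty(J;H^\half)$, and $\psi G\in L^\infty(J;H^1)$ for some localization function $\psi$ equal to $1$ near $\supp\vf$.

\noindent Then for all $t_1,t_2\in J$,
\begin{equation}\label{en-id}
 E_\vf(v(t_2))-E_\vf(v(t_1))=\int_{t_1}^{t_2}\im\big\langle B_\vf(v),[D,\vf]v-\vf G\big\rangle\,dt .
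\end{equation}
In particular, \eqref{en-id} holds with $G=0$ for every solution of \eqref{equa}.
\end{lemma}

\begin{proof}
$(i)$ Here $f(v)\in C(J;L^2)$ and $\partial_tv\in L^\infty(J;L^2)$. Thus $E_\vf(v)$ is Lipschitz in time, with derivative $\re\langle\vf\partial_tv,B_\vf(v)\rangle$. The equation reads
\[
 \vf\partial_tv=-i\big(B_\vf(v)-[D,\vf]v+\vf G\big),
\]
and \eqref{en-id} follows.

$(ii)$ Constants in this part may depend on $v$, $G$ and $\vf$. Let $\rho\ge0$ be a mollifier supported in $[-1,1]$, and write $g_\ve:=\ve^{-1}\rho(\cdot/\ve)*g$. Then $v_\ve\in C(J;H^1)$ solves
\[
 i\partial_tv_\ve=Dv_\ve-f(v_\ve)+G_\ve+c_\ve,\qquad c_\ve:=f(v_\ve)-(f(v))_\ve ,
\]
so $(i)$ applies to $v_\ve$. By weak lower semicontinuity, $v(t)\in H^\half$ for every $t\in J$, and so $v_\ve(t)\to v(t)$ in $H^\half$. Hence $B_\vf(v_\ve)\to B_\vf(v)$ in $H^{-\half}$. By Lemma \ref{lem-comm} and the assumption on $G$, for almost every $t$,
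\[
 [D,\vf]v_\ve-\vf G_\ve\to[D,\vf]v-\vf G\quad\text{in }H^\half .
\]
Both convergences hold with bounds uniform in $t$. By dominated convergence it suffices to show that
\begin{equation}\label{defect}
 \liminf_{\ve\to0}\,a(\ve)=0,\qquad\text{where}\quad a(\ve):=\int_J\|c_\ve\|_{L^2}\|B_\vf(v_\ve)\|_{L^2}\,dt .
\end{equation}

Set $\omega(t,\ve)^2:=\ve^2+\int\min\{1,\ve^2\xi^2\}|\hat v(t,\xi)|^2d\xi$. By Fubini's theorem,
\begin{equation}\label{omega}
 \int_0^1\omega(t,\ve)^2\,\frac{d\ve}{\ve^2}\le C\big(1+\|v(t)\|_{H^{1/2}}^2\big)\le C .
\end{equation}
By Plancherel's theorem, $\|B_\vf(v_\ve)\|_{L^2}\le C\omega/\ve$, and $w_y:=v(\cdot-y)-v$ satisfies $\|w_y\|_{L^2}\le C\omega$ for $|y|\le\ve$.

Write $c_\ve=(f(v_\ve)-f(v))+(f(v)-(f(v))_\ve)$, and let $q\ge4$. We use the Minkowski and H\"older inequalities, the bound \eqref{trud}, and interpolation between $L^2$ and $L^4$. They give
\[
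 \|c_\ve\|_{L^2}\le C\|v\|_{L^{2q}}^2\sup_{|y|\le\ve}\|w_y\|_{L^{\frac{2q}{q-2}}}\le Cq\,\omega^{1-\frac4q}.
\]
For $\ve\le e^{-4}$ choose $q=\ln(1/\ve)$. Since $\omega\ge\ve$, we have $\omega^{-4/q}\le e^4$. Therefore
\[
 a(\ve)\le C\,\frac{\ln(1/\ve)}\ve\int_J\omega(t,\ve)^2dt,
 \qquad\text{and by \eqref{omega},}\qquad
 \int_0^{e^{-4}}\frac{a(\ve)}{\ve\ln(1/\ve)}\,d\ve<\infty .
\]
The function $1/(\ve\ln(1/\ve))$ is not integrable at $0$, so \eqref{defect} holds.
\end{proof}

\subsection{Control of the flux}
For $\frac14\le r\le1$, let $\Omega_r$ denote one of the two families
\[
 \Omega_r=\{|x|<r\}\qquad\text{or}\qquad\Omega_r=\{|x|>2-r\}.
\]
The second family is needed only near spatial infinity. For a solution $u$, set
\[
 e(t,r):=[u(t)]_{\Omega_r}^2 ,
\]
which is nondecreasing in $r$. Given $\frac14\le r<r+3h\le1$, we fix localization functions $\vf,\tilde\vf$ with values in $[0,1]$ such that
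\[
 \vf=1\text{ on }\Omega_r,\quad\supp\vf\subset\Omega_{r+h},\qquad
 \tilde\vf=1\text{ on }\Omega_{r+h},\quad\supp\tilde\vf\subset\Omega_{r+2h},
\]
and $|\partial^\alpha\vf|+|\partial^\alpha\tilde\vf|\le C_\alpha h^{-|\alpha|}$. Their gradients are supported in $B(0,2)$. Let $\ell:=4d+5$.

\begin{lemma}[Flux estimate]\label{lem-flux}
Every solution satisfies
\[
 \Big|\frac d{dt}E_\vf(u(t))\Big|\le\frac Ch\,e(t,r+3h)+Ch^{-\ell}.
\]
\end{lemma}

\begin{proof}
Put $X:=e(t,r+3h)+h^{-4(d+1)}\ge1$. Apply Lemma \ref{lem-prod}, with $\Omega=\Omega_{r+3h}$, to $\vf$, to $\tilde\vf$ and to a fixed multiple of $h\partial_j\vf$. We get
\[
 \|D^\half(\vf u)\|_{L^2}+\|D^\half(\tilde\vf u)\|_{L^2}+h\|D^\half(u\nabla\vf)\|_{L^2}\le CX^\half .
\]
By \eqref{GN}, it follows that
\[
 \|u\|_{L^p(\Omega_{r+h})}\le\|\tilde\vf u\|_{L^p}\le CX^{\frac1p}.
\]
By Lemma \ref{lem-comm}, $[D,\vf]u=\mathcal R\cdot(u\nabla\vf)+K_\vf u$. The second term is the only one that involves the values of $u$ outside $\Omega_{r+3h}$, and it is bounded by the mass:
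\[
 \|K_\vf u\|_{H^1}\le Ch^{-d-2}\le Ch^{-1}X^{\frac1p}\le Ch^{-1}X^\half .
\]
Here we used $2<p\le4$. Since $H^1\subset L^p$ and the Riesz transforms are bounded on $L^p$ and $\dot H^{1/2}$, we obtain
\[
 \|D^\half[D,\vf]u\|_{L^2}\le Ch^{-1}X^\half,\qquad\|[D,\vf]u\|_{L^p}\le Ch^{-1}X^{\frac1p}.
\]
Now Lemma \ref{lem-id} yields
\[
 \Big|\frac d{dt}E_\vf(u)\Big|\le\|D^\half(\vf u)\|_{L^2}\|D^\half[D,\vf]u\|_{L^2}+\|u\|_{L^p(\Omega_{r+h})}^{p-1}\|[D,\vf]u\|_{L^p}\le\frac ChX .\qedhere
\]
\end{proof}

\subsection{Propagation below the ground state mass}

\begin{proposition}[Control of the local energy]\label{prop-key}
Let $0<m<M_Q$. There exist $\tau_*\in(0,1]$ and $C_*>0$, depending only on $d,m,M$, with the following property. Let $u$ be a solution of mass $M$ defined on $[t_0,t_1]$, with $t_1-t_0\le\tau_*$ and
\begin{equation}\label{sub}
 \int_{\Omega_1}|u(t)|^2dx\le m,\qquad t\in[t_0,t_1].
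\end{equation}
Then $e(t,\half)\le C_*\big(e(t_0,1)+1\big)$ for all $t\in[t_0,t_1]$.
\end{proposition}

\begin{proof}
In this proof, constants may also depend on $m$. Let $\kappa:=(m/M_Q)^{1/d}\in(0,1)$.

{\it $(i)$ An inequality with loss of domain.}
Since $\vf=1$ on $\Omega_r$ and $\vf^2\le\tilde\vf^p$, \eqref{GN} and \eqref{sub} give
\[
 e(t,r)\le\|D^\half(\vf u)\|_{L^2}^2
 \le2E_\vf(u)+\frac2p\|\tilde\vf u\|_{L^p}^p
 \le2E_\vf(u)+\kappa\|D^\half(\tilde\vf u)\|_{L^2}^2 .
\]
The leading constant in Lemma \ref{lem-prod} equals $1$. Hence
\[
 \kappa\|D^\half(\tilde\vf u)\|_{L^2}^2\le\sqrt\kappa\,e(t,r+3h)+Ch^{-1}.
\]
The same lemma gives $E_\vf(u(t_0))\le e(t_0,1)+Ch^{-1}$. Integrating Lemma \ref{lem-flux} in time, with $t_1-t_0\le1$, we arrive at
\begin{equation}\label{loss}
 e(t,r)\le\sqrt\kappa\,e(t,r+3h)+\frac Ch\int_{t_0}^te(s,r+3h)\,ds+C\big(e(t_0,1)+h^{-\ell}\big).
\end{equation}

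{\it $(ii)$ Closing the estimate.}
For $\Lambda\ge1$ to be chosen, define
\begin{equation}\label{delta}
 \delta(t,r):=1-r-\Lambda(t-t_0)
\end{equation}
and
\[
 \cN:=\sup\big\{\delta(t,r)^\ell e(t,r):\ t\in[t_0,t_1],\ r\ge\tfrac14,\ \delta(t,r)>0\big\}.
\]
This number is finite, because $u\in C([t_0,t_1];H^\half)$. Fix $\sigma\in(0,\half]$ so small that
\[
 \kappa_1:=\sqrt\kappa\,(1-\sigma)^{-\ell}<1 .
\]
Given $(t,r)$ as in the supremum, write $\delta=\delta(t,r)$ and take $h=\sigma\delta/3$. Then $r+3h\le1$, and for $t_0\le s\le t$,
\[
 e(s,r+3h)\le\cN\big((1-\sigma)\delta+\Lambda(t-s)\big)^{-\ell}.
\]
Consequently
\[
 \sqrt\kappa\,\delta^\ell e(t,r+3h)\le\kappa_1\cN,\qquad
 \frac{\delta^\ell}h\int_{t_0}^te(s,r+3h)\,ds\le\frac{3\,\cN}{\sigma(\ell-1)(1-\sigma)^{\ell-1}\Lambda}.
\]
Multiplying \eqref{loss} by $\delta^\ell$ and taking the supremum, we find
\[
 \cN\le\Big(\kappa_1+\frac C\Lambda\Big)\cN+C\big(e(t_0,1)+1\big),
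\]
with $C$ independent of $\Lambda$. Choose $\Lambda$ so that $\kappa_1+C/\Lambda<1$, and set $\tau_*:=1/(4\Lambda)$. Then $\cN\le C(e(t_0,1)+1)$ and $\delta(t,\half)\ge\frac14$ on $[t_0,t_1]$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
Replace $u$ by $R^{d/2}u(Rt,x_0+Rx)$. This preserves the mass and multiplies the squared seminorms by $R$, so we may assume $x_0=0$ and $R=1$. By \eqref{mass-flux},
\[
 \int_{B(0,1)}|u(t)|^2dx\le m+Ct\le\half(m+M_Q)
\]
for $t\le c$, if $c$ is small. Decreasing $c$ if necessary, we conclude by Proposition \ref{prop-key} with $\half(m+M_Q)$ in place of $m$.
\end{proof}

\section{Proof of mass quantization}\label{Sec-Main}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $\mu$ be given by Lemma \ref{lem-mu}, and define
\[
 S:=\{x\in\R^d:\ \mu(\{x\})\ge M_Q\}=\{x_k\}_{k=1}^K,\qquad m_k:=\mu(\{x_k\}).
\]
Then $K\le M/M_Q$.

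{\it Step 1. Energy bounds away from $S$.}
Let $x\notin S$. Choose $R_x>0$ and $m<M_Q$ with $\mu\big(\overline{B(x,R_x)}\big)<m$. Then $\int_{B(x,R_x)}|u(t)|^2dy\le m$ on some interval $[t_0,T)$, and we may assume $T-t_0\le\tau_*R_x$. We rescale and apply Proposition \ref{prop-key} on $[t_0,t_1]$ for each $t_1<T$. Since $u$ is bounded in $H^\half$ on $[0,t_0]$, this gives
\[
 \sup_{t<T}\,[u(t)]_{B(x,R_x/2)}<\infty .
\]
By \eqref{tight}, there is $R$ such that $\int_{|x|>R}|u(t)|^2dx\le\half M_Q$ for all $t<T$. The same argument with the second family $\Omega_r$ gives
\[
 \sup_{t<T}\,[u(t)]_{\{|x|>3R/2\}}<\infty .
\]

Let $\chi$ be a localization function vanishing near $S$. Its support is covered by $\{|x|>2R\}$ and finitely many balls $B(x,R_x/4)$ with $x\notin S$. A partition of unity and Lemma \ref{lem-prod} show that
\begin{equation}\label{bdd}
 \sup_{t<T}\|\chi u(t)\|_{H^{1/2}}<\infty .
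\end{equation}
If $S$ were empty, we could take $\chi=1$, and $u$ would not blow up. Hence $K\ge1$.

{\it Step 2. Convergence in $L^2$.}
By \eqref{bdd} and \eqref{GN}, $u(t)$ is bounded in $L^p$ outside any neighbourhood of $S$. Thus $\chi f(u)$ is bounded in $L^{p'}\subset H^{-1}$, and so
\[
 \partial_t(\chi u)=-i\chi Du+i\chi f(u)
\]
is bounded in $H^{-1}$. Therefore $\chi u(t)$ converges in $H^{-1}$ as $t\to T^-$. By interpolation with \eqref{bdd}, it converges in $L^2$.

These limits define a function $u^*$ on $\R^d\setminus S$, with $\|u^*\|_{L^2}^2\le M$ and $\chi u^*\in H^\half$. We have $u(t)\to u^*$ in $L^2$ outside any neighbourhood of $S$. Hence $\mu=|u^*|^2dx$ on $\R^d\setminus S$, which proves $(i)$. Moreover, $u(t)\rightharpoonup u^*$ weakly in $L^2(\R^d)$, so that
\begin{equation}\label{sing}
 |u(t)-u^*|^2\rightharpoonup\sum_{k=1}^Km_k\delta_{x=x_k},\qquad\|u(t)-u^*\|_{L^2}^2\to\sum_{k=1}^Km_k .
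\end{equation}

{\it Step 3. Convergence in the energy space for $d=1$.}
Let $\vf,\psi,\chi$ be localization functions vanishing near $S$, with $\psi=1$ near $\supp\vf$ and $\chi=1$ near $\supp\psi$. Set $v(t):=\chi u(t)$ for $t<T$ and $v(T):=\chi u^*$. By Steps 1 and 2,
\[
 v\in C([0,T];L^2)\cap L^\infty([0,T];H^\half).
\]
It solves $i\partial_tv=Dv-f(v)+G$ with
\[
 G=-[D,\chi]u+(\chi^3-\chi)|u|^2u .
\]
Since $u$ is bounded in $L^6(\supp\chi)$, we have $G\in L^\infty([0,T];L^2)$.

Next, $\psi G=\psi D((1-\chi)u)$. The supports of $\psi$ and $1-\chi$ are at positive distance, and off the diagonal the kernel of $D$ is $-\pi^{-1}|x-y|^{-2}$. By Young's inequality, $\psi G\in L^\infty([0,T];H^1)$.

Thus Lemma \ref{lem-id}\,$(ii)$ applies on the closed interval $[0,T]$. The integrand in \eqref{en-id} is bounded, so
\[
 |E_\vf(v(T))-E_\vf(v(t))|\le C(T-t).
\]
By interpolation, $v(t)\to v(T)$ in $L^4$. It follows that $\|D^\half(\vf u(t))\|_{L^2}\to\|D^\half(\vf u^*)\|_{L^2}$. As $\vf u(t)\rightharpoonup\vf u^*$ in $H^\half$, the convergence is strong. Since $\vf$ is an arbitrary localization function vanishing near $S$, this completes the proof of $(ii)$.

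{\it Step 4. Concentration in the cones.}
Let $\mathcal B_k(t):=B(x_k,A(T-t))$. By \eqref{atom},
\[
 \int_{\mathcal B_k(t)}|u(t)|^2dx\ge m_k-\frac CA .
\]
For $t$ close to $T$ these balls are disjoint, and $\|u^*\|_{L^2(\mathcal B_k(t))}\to0$. Comparing with \eqref{sing} and using $K\le M/M_Q$, we obtain \eqref{cone}.

Finally, fix $A$ with $C/A\le\half M_Q$. Since $d(1-\frac2p)=\frac2p$, H\"older's inequality gives, for $t$ close to $T$,
\[
 \half M_Q\le\int_{\mathcal B_k(t)}|u(t)|^2dx\le C(T-t)^{\frac2p}\|\vf u(t)\|_{L^p(\mathcal B_k(t))}^2 .
\]
By \eqref{GN}, this implies \eqref{rate} when $|\vf|\le1$. For general $\vf$, write $\vf=\vf_0+\vf_1$, where $\vf_1$ vanishes near $S$, and $\vf_0$ is supported so close to $x_k$ and the other points of $S$ that it splits into pieces with disjoint supports, the one at $x_k$ having values in $[0,1]$. The term $\vf_1u$ is bounded in $H^\half$ by \eqref{bdd}. The cross terms between the pieces of $\vf_0u$ are bounded by the mass, because the kernel of $D$ is integrable away from the diagonal. Hence \eqref{rate} holds for $\vf$ as well, with a larger $C$.
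\end{proof}

\section{Bubbles and regularity}\label{Sec-Fine}

In this section constants may depend on $u$.

\subsection{Bubbles at the singularities}

\begin{proof}[Proof of Theorem \ref{thm-bubble}]
Fix $\vf\in C_c^\infty$ with $0\le\vf\le1$, $\vf=1$ near $x_k$ and $S\cap\supp\vf=\{x_k\}$. Put $N(t):=\|D^\half(\vf u(t))\|_{L^2}$. By \eqref{rate}, $N(t)\to\infty$.

{\it $(i)$ Choice of the times.}
By Theorem \ref{thm-main}\,$(ii)$, $u\nabla\vf$ is bounded in $H^\half$. By Lemma \ref{lem-comm}, so is $[D,\vf]u$. Since $u$ is bounded in $L^p(\{0<\vf<1\})$, we also have
\[
 E(\vf u)=E_\vf(u)+O(1),\qquad\|\vf f(u)\|_{L^{p'}}^{p'}\le\|\vf u\|_{L^p}^p+C\le C(1+N)^2 .
\]
Lemma \ref{lem-id} then gives $|\frac d{dt}E_\vf(u)|\le C(1+N)^{2-\frac2p}$. For large $n$, let $t_n$ be the first time at which $N=n$. Then $t_n\to T$, and $E(\vf u(t_n))\le Cn^{2-\frac2p}$. Thus
\begin{equation}\label{small-en}
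 \limsup_{n\to\infty}\frac{E(\vf u(t_n))}{N(t_n)^2}\le0 .
\end{equation}
If $K=1$, then $(1-\vf)u$ is bounded in $H^\half$, so $E(\vf u)=E(u_0)+O(1+N)$. In that case \eqref{small-en} holds along every sequence $t_n\to T$.

{\it $(ii)$ Extraction of the bubble.}
Let $\la_n:=N(t_n)^{-2}$, so that $\la_n\le C(T-t_n)$. The functions $g_n:=\la_n^{d/2}(\vf u)(t_n,\la_n\,\cdot)$ satisfy
\[
 \|g_n\|_{L^2}^2\le M,\qquad\|D^\half g_n\|_{L^2}=1,\qquad\limsup_nE(g_n)\le0 .
\]
By Lemma \ref{lem-prof}, along a subsequence there are $y_n\in\R^d$ and $V\ne0$ with $E(V)\le0$ such that
\[
 \la_n^{\frac d2}(\vf u)(t_n,y_n+\la_n\,\cdot)\rightharpoonup V\quad\text{in }H^\half .
\]
By \eqref{GN}, $\|V\|_{L^2}^2\ge M_Q$. Since $\la_n\to0$, the same rescalings of the fixed function $\vf u^*$ tend weakly to $0$ in $L^2$. Hence, by \eqref{sing},
\[
 W_n:=\la_n^{\frac d2}\big(\vf(u(t_n)-u^*)\big)(y_n+\la_n\,\cdot)\rightharpoonup V\ \text{ in }L^2,\qquad\|W_n\|_{L^2}^2\to m_k .
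\]
In particular $\|V\|_{L^2}^2\le m_k$.

Suppose that $|y_n-x_k|/(T-t_n)\to\infty$ along a subsequence. Then for each $A$, the ball $B(x_k,A(T-t_n))$ leaves every compact set in the rescaled variable. By \eqref{cone}, $\|V\|_{L^2}^2\le C/A$ for all $A$, which is impossible. So $|y_n-x_k|=O(T-t_n)$. In the rescaled variable, $\vf$ therefore equals $1$ on any given compact set for large $n$, and it can be dropped from the weak limit.

If $m_k=M_Q$, then $\|V\|_{L^2}^2=M_Q$ and $W_n\to V$ strongly in $L^2$. As $E(V)\le0$, the function $V$ optimizes \eqref{GN}. So $V=e^{i\gamma}b^{d/2}Q(b(\cdot-y))$, and we absorb $b$ and $y$ into $\la_n$ and $y_n$.
\end{proof}

\subsection{Regularity away from the singularities}

\begin{proof}[Proof of Theorem \ref{thm-reg}]
We have $u\in C([0,T);H^n)$. It suffices to bound $u(t)$ in $H^n$ near a point $x_0\notin S$. After a translation and a rescaling, $x_0=0$ and $u(t)$ is bounded in $H^\half((-1,1))$. For $\frac14\le r\le1$ let $\Omega_r=(-r,r)$ and
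\[
 Y(t,r):=2+\|\partial_x^nu(t)\|_{L^2(\Omega_r)} .
\]
Then $\|u\|_{H^n(\Omega_r)}\le CY$. We apply \eqref{BG} and \eqref{moser} to an extension of $u|_{\Omega_r}$, using an extension operator bounded on $H^\half$ and on $H^n$. This gives, uniformly in $r$,
\[
 \|\partial_x^nf(u)\|_{L^2(\Omega_r)}\le CY\ln Y .
\]

Let $\frac14\le r<r+h\le1$ and let $\vf$ be as in Section \ref{Sec-Energy}. The function $w:=\vf\partial_x^nu$ solves
\[
 i\partial_tw=Dw-[D,\vf]\partial_x^nu-\vf\partial_x^nf(u).
\]
By Lemma \ref{lem-comm}, $\|[D,\vf]\partial_x^nu\|_{L^2}\le Ch^{-1}Y(t,r+h)+Ch^{-n-2}$. Since $e^{-itD}$ is unitary on $L^2$, Duhamel's formula gives, for $t_0\le t<T$,
\begin{equation}\label{Y}
 Y(t,r)\le Y(t_0,1)+C\int_{t_0}^t\Big(\big(h^{-1}+\ln Y(s,r+h)\big)Y(s,r+h)+h^{-n-2}\Big)ds,
\end{equation}
where $C$ does not depend on $t_0$.

With $\delta$ as in \eqref{delta}, define the finite nondecreasing function
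\[
 \cN(t):=2+\sup\big\{\delta(s,r)^{n+2}Y(s,r):\ t_0\le s\le t,\ r\ge\tfrac14,\ \delta(s,r)>0\big\}.
\]
In \eqref{Y} take $h=\half\delta(t,r)$. For $t_0\le s\le t$,
\[
 Y(s,r+h)\le\cN(s)\big(h+\Lambda(t-s)\big)^{-n-2},\qquad\ln Y(s,r+h)\le\ln\cN(s)+\frac{n+2}h .
\]
Multiplying \eqref{Y} by $\delta(t,r)^{n+2}$ and taking the supremum, we get
\[
 \cN(t)\le Y(t_0,1)+C+\frac C\Lambda\cN(t)+C\int_{t_0}^t\cN(s)\ln\cN(s)\,ds .
\]
Choose $\Lambda\ge2C$, and then $t_0$ with $\Lambda(T-t_0)\le\frac14$. By the logarithmic Gronwall inequality, $\cN$ is bounded on $[t_0,T)$. Hence $Y(t,\half)$ is bounded. The last assertion follows by interpolation with the $L^2$ convergence.
\end{proof}

\appendix

\section{The half-wave operator and the energy space}

Let $\mathcal R$ be the vector of Riesz transforms, with symbol $-i\xi/|\xi|$. The next lemma is an elementary substitute, for smooth $\vf$, for Calder\'on's commutator estimate \cite{C65}.

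\begin{lemma}[Commutator]\label{lem-comm}
For a localization function $\vf$, we have
\[
 [D,\vf]g=\mathcal R\cdot(g\nabla\vf)+K_\vf g,\qquad\|K_\vf g\|_{H^1}\le C\|\nabla\vf\|_{H^{d+1}}\|g\|_{L^2}.
\]
In particular, $[D,\vf]$ is bounded on $L^2$ and on $H^\half$. If $d=1$ and $n\ge1$, then also
\[
 \|K_\vf\partial_x^ng\|_{L^2}\le C_n\|\vf'\|_{H^{n+1}}\|g\|_{L^2}.
\]
\end{lemma}

\begin{proof}
We may assume $\vf\in C_c^\infty$. Up to a normalizing constant, the kernel of $[D,\vf]$ in Fourier variables is $\hat\vf(\xi-\eta)(|\xi|-|\eta|)$. Write
\[
 |\xi|-|\eta|=\frac\xi{|\xi|}\cdot(\xi-\eta)+b(\xi,\eta),\qquad b(\xi,\eta)=\frac{\xi\cdot\eta}{|\xi|}-|\eta| .
\]
The first term gives $\mathcal R\cdot(g\nabla\vf)$, and the second defines $K_\vf$. We have $|b|\le2|\xi-\eta|$ and
\[
 |\xi|\,|b|=|\xi||\eta|-\xi\cdot\eta\le\half|\xi-\eta|^2 .
\]
By Young's inequality, the norm of $K_\vf:L^2\to H^1$ is at most
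\[
 C\int(1+|\zeta|)|\zeta||\hat\vf(\zeta)|d\zeta\le C\|\nabla\vf\|_{H^{d+1}} .
\]
If $d=1$, then $b=0$ unless $\xi\eta<0$, and in that case $|\eta|\le|\xi-\eta|$. So $|b||\eta|^n\le2|\xi-\eta|^{n+1}$, which gives the last estimate.
\end{proof}

\begin{lemma}[Localization]\label{lem-prod}
Let $\Omega$ be open. Suppose that $|\vf|\le1$, $|\nabla\vf|\le L/h$ and $\dist(\supp\vf,\R^d\setminus\Omega)\ge h$. Then
\[
 \|D^\half(\vf g)\|_{L^2}\le[g]_\Omega+C_Lh^{-\half}\|g\|_{L^2}.
\]
\end{lemma}

\begin{proof}
The difference $\vf(x)g(x)-\vf(y)g(y)$ equals
\[
 1_\Omega(y)\vf(x)\big(g(x)-g(y)\big)+1_\Omega(y)\big(\vf(x)-\vf(y)\big)g(y)+1_{\R^d\setminus\Omega}(y)\vf(x)g(x).
\]
Take norms in $L^2(c_d|x-y|^{-d-1}dxdy)$. The first term contributes at most $[g]_\Omega$. The other two contribute at most $C_Lh^{-1/2}\|g\|_{L^2}$, because
\[
 \int\min\Big\{1,\frac{|z|^2}{h^2}\Big\}\frac{dz}{|z|^{d+1}}\le\frac Ch .\qedhere
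\]
\end{proof}

On the line we use three standard inequalities, for $q\ge4$ and integers $n\ge1$:
\begin{align}
 \|g\|_{L^q}&\le C\sqrt q\,\|g\|_{H^{1/2}},\label{trud}\\
 \|g\|_{L^\infty}^2&\le C\big(1+\|g\|_{H^{1/2}}^2\big)\ln\big(2+\|g\|_{H^1}\big),\label{BG}\\
 \||g|^2g\|_{H^n}&\le C_n\|g\|_{L^\infty}^2\|g\|_{H^n}.\label{moser}
\end{align}
The first follows from the Hausdorff--Young and H\"older inequalities. The second is the Brezis--Gallou\"et inequality \cite{BG80}, and the third is the tame product estimate.

\begin{lemma}[A profile of nonpositive energy]\label{lem-prof}
Let $(g_n)$ be bounded in $H^\half(\R^d)$, with $\|D^\half g_n\|_{L^2}=1$ and $\limsup_nE(g_n)\le0$. Then, along a subsequence, there are $z_n\in\R^d$ such that $g_n(\cdot+z_n)\rightharpoonup V$ in $H^\half$, with $V\neq0$ and $E(V)\le0$.
\end{lemma}

\begin{proof}
We use the profile decomposition for the subcritical embedding $H^\half\subset L^p$; see \cite{G98}, \cite{HK05} and the appendix of \cite{LL11}. Along a subsequence, it provides at most countably many weak limits $V^j$ of translates of $g_n$, such that
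\[
 \sum_j\|D^\half V^j\|_{L^2}^2\le1,\qquad\sum_j\|V^j\|_{L^p}^p=\lim_n\|g_n\|_{L^p}^p .
\]
By assumption the last limit is at least $p/2$. Hence some $V^j$ are nonzero, and $\sum_jE(V^j)\le0$. So one of the nonzero profiles has nonpositive energy.
\end{proof}

\end{document}
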